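# Igusa's theorems for families with big monodromy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Igusa proved that the Hasse invariant of the universal elliptic curve has simple zeros, and that the monodromy of its $p$-adic Tate module in characteristic $p$ is $\mathbb Z_p^\times$. We extend these results to every family of abelian varieties, or of smooth projective varieties, that is defined over a number field and has big monodromy. For all large $p$, the unit-root monodromy group of the reduction is $\mathrm{GL}_h(\mathbb Z_p)$. Over a curve, all but $O(p^{1-\delta})$ zeros of the Hasse invariant are simple, which yields an asymptotic Deuring formula. The main tool is a version of Stepanov's method for solutions modulo $p$ of Picard–Fuchs equations.

## 1. Introduction

Let $S$ be a smooth geometrically connected variety over a number field $E$, and let $f:X\to S$ be a polarized smooth projective family with geometrically connected fibres. Fix an integer $n$ between $1$ and the relative dimension. Let $N$ be the rank of the primitive cohomology in degree $n$, and assume that $h:=\dim H^n(X_s,\mathcal O)$ is positive.

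For a prime $\mathfrak p$ of good reduction above $p$, let $S_{\mathfrak p}$ be the geometric special fibre. We call a fibre $X_s$ *ordinary* if Frobenius is bijective on $H^n(X_s,\mathcal O)$. The determinant of this map is the *Hasse invariant*. On the ordinary locus the groups $H^n_{\text{ét}}(X_s,\mathbb Z_p)$ form the unit-root local system, which defines a representation
$$\rho_{\mathfrak p}:\pi_1(S_{\mathfrak p}^{\rm ord})\longrightarrow \mathrm{GL}_h(\mathbb Z_p).$$
For abelian varieties and $n=1$, the associated covering is the Igusa tower. For the Legendre family, Igusa showed that the Hasse invariant has simple zeros [Ig1] and that $\rho_{\mathfrak p}$ is surjective [Ig2]. We study the extension of these two theorems to other families.

The first problem is to determine the image of $\rho_{\mathfrak p}$. For $\ell$-adic cohomology with $\ell\ne p$, Zariski density of the complex monodromy gives a full image for almost all $\ell$ [MVW, No]. For $\ell=p$, the image is known for universal families: abelian varieties and curves [FC, Ek], hyperelliptic curves [AP], and many Shimura varieties [CO, vHX]. The proofs use boundary strata, Hecke correspondences or versal deformations, which an arbitrary subvariety does not provide. D'Addezio's parabolicity theorem [DA] applies in general, but describes only the Zariski closure. Moreover, Cheng [Ch, Theorems 1.12 and 1.14] recently constructed a generically ordinary family in characteristic $2$ with big $\ell$-adic monodromy and non-surjective unit-root monodromy.

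The second problem is to count the non-ordinary fibres when $S$ is a curve. Intersection theory counts them with multiplicity. Cavalieri and Pries [CP] computed this mass for families of cyclic covers, and deduced the growth of the actual number of fibres for fourteen special families. For Teichmüller curves, Bogo and Li [BL] counted the zeros of each partial Hasse invariant, which gives upper and lower bounds of different asymptotic sizes.

We solve both problems for large $p$ under the following assumption. The family has *big monodromy* if the Zariski closure of the monodromy of $\pi_1(S(\mathbb C))$ on primitive cohomology contains $\mathrm{Sp}_N$ ($n$ odd), or contains $\mathrm{SO}_N$ with $N\ge 2h+3$ ($n$ even).

**Theorem 1.1.** *Assume that $X/S$ has big monodromy. For all but finitely many $\mathfrak p$, the locus $S_{\mathfrak p}^{\rm ord}$ is non-empty and the image of $\rho_{\mathfrak p}$ is $\mathrm{GL}_h(\mathbb Z_p)$.*

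When $S$ is a curve, choose a finite cover of its completion over which the family has semistable reduction, and put $\lambda=(\det R^nf_*\mathcal O)^\vee$ on this cover. We write $\deg\lambda$ for its degree divided by the degree of the cover.

**Theorem 1.2.** *Assume that $S$ is a curve and that $X/S$ has big monodromy. Let $d$ be the dimension of the Grassmannian of isotropic $h$-planes in the primitive cohomology. The number of non-ordinary fibres over $S_{\mathfrak p}$ is*
$$p\deg\lambda+O\big(p^{1-1/(2d)}\big),$$
*and all but $O(p^{1-1/(2d)})$ of them are simple zeros of the Hasse invariant.*

**Theorem 1.3.** *Let $X/S$ be a polarized abelian scheme over a curve, with an action up to isogeny of a product of totally real fields fixed by the Rosati involution. Let $H_1,\dots,H_r$ be the eigenspaces in $H^1(X_s,\mathbb C)$, of dimensions $2g_i$, and assume that the monodromy is Zariski dense in $\prod\mathrm{Sp}(H_i)$. Then the conclusions of Theorem 1.2 hold with $d=\sum g_i(g_i+1)/2$.*

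The proofs start from the conjugate filtration, which is a solution modulo $p$ of the Picard–Fuchs system with height about $p$. We show that it satisfies no algebraic equation whose degree is below a small power of $p$. Stepanov's method then shows that it rarely meets a fixed subvariety of codimension two, and this proves Theorems 1.2 and 1.3. A local computation at one simple zero gives the surjectivity of $\det\rho_{\mathfrak p}$. Finally, if the image of $\rho_{\mathfrak p}$ were small modulo $p$, it would preserve a subspace of tensors of bounded height, and this would produce a forbidden equation.

The height bound in the last step is the argument that Adamczewski, Bell and Delaygue apply to Frobenius equations of order one [ABD, Section 4]. Stepanov's method [Ste] was combined with differential equations by Mit'kin, by Heath-Brown [HB] and by Ghosh and Ward [GW], in order to count roots in $\mathbb F_p$. The use of the Picard–Fuchs equation to bound multiplicities goes back to [Ig1]; see also [Og].

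**Remark 1.4.** We do not make the exceptional primes explicit, and we do not determine the $p$-rank of the non-ordinary fibres. The condition $N\geq 2h+3$ excludes, for example, symmetric squares, whose Hasse invariants are squares.

Applications are given in Section 8. To our knowledge, even the following one is new.

**Corollary 1.5.** *Let $P\in\overline{\mathbb Q}[x,y]$ be irreducible, involve both variables, and not be a scalar multiple of a modular polynomial. Modulo $\mathfrak p$, the equation $P(j,j')=0$ has $O(p^{3/4})$ solutions in supersingular invariants. In particular, there are $O(p^{3/4})$ values of $j$ for which $j$ and $j+1$ are both supersingular.*

## 2. Notation

**2.1. Primes and constants.** We let $\mathscr O$ be the ring of integers of $E$ with finitely many primes inverted, and we invert more when needed. "Large $\mathfrak p$" means all but finitely many $\mathfrak p$. We write $k$ for an algebraic closure of $\mathscr O/\mathfrak p$. The letter $c$ denotes positive constants that depend only on the data in characteristic zero and may change from line to line.

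**2.2. Curves.** Let $C$ be a smooth projective curve over $\mathscr O$ with geometrically connected fibres. Let $D$ be a non-empty union of disjoint sections, $U=C\setminus D$, and $\partial$ a nowhere vanishing vector field on $U$. We put
$$K=k(C_{\mathfrak p}),\qquad \mathcal L(B)=H^0(C_{\mathfrak p},\mathcal O(BD)).$$
Subbundles are always saturated. A subspace of the generic fibre of a vector bundle determines a subbundle, and thus has a degree.

**2.3. Connections.** We identify a connection with the operator $\nabla=\nabla_\partial$, and call a subspace *horizontal* if it is stable under $\nabla$. A regular singular connection on $U_E$ with unipotent local monodromy has Deligne's *canonical extension* to $C$. This is a logarithmic connection with nilpotent residues, and it has degree zero.

A subspace with Plücker vector $w$ is stable under a linear map or a connection $\Theta$ if and only if the $2\times2$ minors of the pair $(w,\Theta w)$ vanish.

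## 3. A zero estimate for horizontal points

### 3.1. A gap principle

**Lemma 3.1.** *Let $\mathcal E=\bigoplus\mathcal E_i$ be a sum of canonical extensions whose complex monodromy representations are irreducible and pairwise non-isomorphic. For large $\mathfrak p$, every horizontal subbundle of $\mathcal E_{\mathfrak p}$ of degree greater than $-p$ is a sum of some of the $\mathcal E_{i,\mathfrak p}$.*

*Proof.* A horizontal subbundle has nilpotent residues. By the residue theorem for its determinant, its degree is divisible by $p$. Under our assumption the degree is therefore non-negative. It is also at most $c$.

The horizontal subsheaves of $\mathcal E$ with degree in $[0,c]$ are parametrized by a closed subscheme of a finite union of Quot schemes over $\mathscr O$. In characteristic zero, the saturation of such a subsheaf is a partial sum of the $\mathcal E_i$. This sum has degree zero, so it equals the subsheaf. The complement of the sections defined by the partial sums is thus of finite type over $\mathscr O$ with empty generic fibre. It lies over finitely many primes. ∎

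### 3.2. Horizontal points of flag varieties

Let $G$ be a product of split groups $\mathrm{Sp}_{2g}$ ($g\geq1$) and $\mathrm{SO}_N$ ($N\ge5$), with Lie algebra $\mathfrak g=\bigoplus\mathfrak g_i$. Let $Y$ be a flag variety of $G$ of dimension $d\ge1$, and $L$ a very ample $G$-linearized line bundle on $Y$. The modules $R_m=H^0(Y,L^m)$ commute with reduction and have rank between $m^d/c$ and $cm^d$. The ring $\bigoplus R_m$ is generated in degree one [Ja, II.4 and II.14].

Fix $A\in\mathfrak g\otimes\mathcal O(U)$. It defines a connection $\nabla=\partial+A$ in every representation of $G$. Modulo $\mathfrak p$, write $\partial^p=u\partial$. Then $\nabla^p-u\nabla$ is the action of the $p$-curvature $\psi\in\mathfrak g\otimes K$, which does not depend on the representation. In Sections 3 and 4 we assume the following.

- **(A)** The connection is regular singular, its local monodromy is unipotent, and its monodromy is Zariski dense in $G$.
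- **(B)** For large $\mathfrak p$, every component of $\psi$ in $\bigoplus\mathfrak g_i\otimes K$ is non-zero.

A point $\sigma\in Y(K)$ is *horizontal* if the corresponding line in $R_1^\vee\otimes K$ is horizontal. It extends to a morphism on $C_{\mathfrak p}$, and we put $\operatorname{ht}\sigma=\deg\sigma^*L$. If $z$ generates the line and $\nabla z=\eta z$, then
$$\partial\big(P(z)\big)=(\nabla P)(z)+m\eta P(z)\qquad(P\in R_m\otimes K).\tag{3.1}$$
There is also a constant $c_1$, independent of $m$, $B$ and $\mathfrak p$, such that
$$\nabla\big(R_m\otimes\mathcal L(B)\big)\subset R_m\otimes\mathcal L(B+c_1).\tag{3.2}$$

**Proposition 3.2.** *There is $c_0>0$ with the following property for large $\mathfrak p$. Let $m\ge1$ and $B\ge0$ satisfy $m^d(B+m^d)\le c_0p$. Then no non-zero $P\in R_m\otimes\mathcal L(B)$ vanishes at a horizontal point of $Y(K)$.*

*Proof.* Let $\mathcal N\subset R_m\otimes K$ be the span of all the $\nabla^jP$, and let $\nu\le cm^d$ be its dimension. By (3.2), its Plücker vector
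$$w=P\wedge\nabla P\wedge\dots\wedge\nabla^{\nu-1}P$$
has coordinates in $\mathcal L(B_1)$, where $B_1=\nu B+c_1\nu^2$.

Let $\mathfrak s\subset\mathfrak g\otimes K$ be the stabilizer of $\mathcal N$. Since $\mathcal N$ is horizontal, $\mathfrak s$ is horizontal and contains $\psi$. It is the kernel of the map sending $\xi$ to the minors of $(w,\xi w)$, and the matrix of this map has entries in $\mathcal L(2B_1)$. The image is a subsheaf of a sum of copies of $\mathcal O(2B_1D)$ and has rank at most $\dim\mathfrak g$. Hence $\mathfrak s$ has degree at least $-cB_1$ in $\mathfrak g\otimes\mathcal O_{C_{\mathfrak p}}$.

Passing to the canonical extension changes this degree by a bounded amount. For $c_0$ small, the new degree exceeds $-p$. By (A) and Lemma 3.1, $\mathfrak s$ is a sum of some of the $\mathfrak g_i\otimes K$. By (B), it is all of $\mathfrak g\otimes K$.

A root subgroup acts on $R_m$ by $\sum_j t^j\xi^{(j)}$, where the $\xi^{(j)}$ are the divided powers of a root vector $\xi$. For weight reasons, $\xi^{(j)}=0$ when $j>cm$. For $c_0$ small we have $cm<p$, so the action is by $\sum_{j<p}t^j\xi^j/j!$. Thus $\mathcal N\otimes\overline K$ is stable under $G(\overline K)$.

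The common zero locus of $\mathcal N$ is therefore a $G$-stable proper subset of $Y_{\overline K}$, so it is empty. On the other hand, by (3.1), it contains every horizontal point at which $P$ vanishes. ∎

## 4. Intersections in codimension two

**Theorem 4.1.** *Assume (A) and (B). Let $Z\subset Y\times U$ be a closed subscheme whose fibre over the generic point of $U_E$ is empty or has codimension at least two. For large $\mathfrak p$, every horizontal point $\sigma\in Y(K)$ satisfies*
$$\#\{x\in U(k):(\sigma(x),x)\in Z\}\le c\big(p^{-1/(2d)}\operatorname{ht}\sigma+1\big).$$

*Proof.* Replace $Z$ by the closure in $Y\times C$ of its generic fibre. For large $\mathfrak p$ this changes the count by a bounded amount. We may assume that $Z$ is non-empty, so that $d\ge2$. After inverting finitely many primes, $Z$ is flat over $C$.

The bundle $L(D)$ is ample on $Z$. By flatness and Serre vanishing over $\mathscr O$, for $m\ge c$ we have
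$$h^0\big(Z_{\mathfrak p},L^m(mD)\big)\le cm^{d-1},\qquad h^0\big(Z_{\mathfrak p}|_D,L^m\big)\le cm^{d-2}.$$
Adding copies of $D$ one at a time gives
$$h^0\big(Z_{\mathfrak p},L^m(BD)\big)\le c\,m^{d-2}B\qquad(B\ge m).\tag{4.1}$$

Fix a small $\varepsilon>0$, and put $m=\lfloor\varepsilon p^{1/(2d)}\rfloor$ and $T=\lfloor\varepsilon m^2\rfloor$. We look for a non-zero $P\in R_m\otimes\mathcal L(m^2)$ such that $\nabla^jP$ vanishes on $Z_{\mathfrak p}$ for all $j<T$. The number of unknowns is at least $m^{d+2}/c$. By (3.2) and (4.1), the number of linear conditions is at most $cTm^d\le c\varepsilon m^{d+2}$. Such a $P$ therefore exists when $\varepsilon$ is small.

Since $m^d(m^2+m^d)\le 2m^{2d}\le c_0p$, Proposition 3.2 shows that $P(\sigma)$ is a non-zero section of $\sigma^*L^m(m^2D)$. Let $x\in U(k)$ satisfy $(\sigma(x),x)\in Z$, and let $z$ generate the line $\sigma$ near $x$. By (3.1) and induction, $\partial^j(P(z))$ vanishes at $x$ for all $j<T$. As $T<p$, the section $P(\sigma)$ vanishes at $x$ to order at least $T$. The number of such points is thus at most
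$$\frac{m\operatorname{ht}\sigma+m^2\deg D}{T},$$
which gives the claimed bound. ∎

## 5. Zeros of the Hasse invariant

We prove Theorems 1.2 and 1.3 together, taking $r=1$ in the first case and $n=1$ in the second.

### 5.1. Preparation of the family

The statements are unaffected by enlarging $E$, removing finitely many points from $S$, or passing to a finite étale cover. By semistable reduction [KKMS], we may assume that $S=U$ and that the family extends to a semistable one over $C$. From now on $\deg\lambda$ is the degree on $C$.

Let $H$ be the primitive part of the logarithmic de Rham cohomology. It is a canonical extension, and it is filtered by Hodge subbundles $F^j$ [St]. We have
$$\pi:H\to Q:=H/F^1=R^nf_*\mathcal O,\qquad F^1=(F^n)^\perp .$$
There are compatible decompositions $H=\bigoplus H_i$ and $Q=\bigoplus Q_i$. Put $h_i=\operatorname{rank}Q_i$.

After a further cover and an enlargement of $D$, the $Q_i$ are trivial on $U$, and each $H_i$ has a frame on $U$ in which its bilinear form is the standard split one. The Gauss–Manin connection then has the form $\partial+A$ of Section 3.2, for the product $G$ of the symplectic or special orthogonal groups of the $H_i$. It satisfies (A).

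The Kodaira–Spencer map $\theta=\pi\nabla|_{F^1}$ is linear. Each of its components $\theta_i$ is non-zero, since $H_i$ is irreducible and $F^1\cap H_i$ is a non-zero proper subbundle.

For large $\mathfrak p$ we use three standard facts. Here $\mathrm{Fr}$ denotes the absolute Frobenius of $C_{\mathfrak p}$.

1. The first step of the conjugate filtration is an isomorphism $\varphi$ from $\mathrm{Fr}^*Q$ onto an isotropic subbundle $\mathcal C\subset H_{\mathfrak p}$, over all of $C_{\mathfrak p}$. The sections $\varphi(\mathrm{Fr}^*q)$ are killed by $\nabla$, and $\pi\varphi$ is the Hasse–Witt map ([Ka1, Section 2], [Il2]).
2. The image of the $p$-curvature on $H\otimes K$ contains $\varphi(\mathrm{Fr}^*\operatorname{im}\theta)$ [Ka1, Theorem 3.2].
3. The map $\varphi$ commutes with endomorphisms of the family. Hence $\mathcal C=\bigoplus\mathcal C_i$, where $\mathcal C_i\subset H_i$ has rank $h_i$ and is the image of $\mathrm{Fr}^*Q_{i'}$, for a permutation $i\mapsto i'$.

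Facts 2 and 3 imply (B). By Lemma 3.1, each $\mathcal C_i$ has degree at most $-p$. Since $\deg\mathcal C=-p\deg\lambda$, we get $\deg\lambda>0$.

Let $Y_i$ be the Grassmannian of isotropic $h_i$-planes for the standard form on $H_i$, with Plücker bundle $L_i$. Put $Y=\prod Y_i$ and $L=\boxtimes L_i$. Under our hypotheses $\operatorname{Pic}Y_i=\mathbb ZL_i$; this is where $N\ge2h+3$ is used. The subbundle $\mathcal C$ defines a horizontal point $\sigma\in Y(K)$ with
$$\operatorname{ht}\sigma=p\deg\lambda+O(1).\tag{5.1}$$

### 5.2. Multiplicities

Let $M_i\subset\bigwedge^{h_i}H_i$ be the direct summand spanned by Plücker vectors of isotropic subspaces. It is the kernel of contraction in the symplectic case, and the whole exterior power in the orthogonal case. Its monodromy is irreducible, and its rank $e_i$ is at least $2$.

The map $\pi$ induces a non-zero map $\ell_i:M_i\to\det Q_i$. After a local trivialization of $\det Q_i$, we view $\ell_i$ as a linear form. By irreducibility, $\ell_i,\nabla\ell_i,\dots,\nabla^{e_i-1}\ell_i$ are independent in characteristic zero. Enlarging $D$, we may assume that
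$$\ell_i,\ \nabla\ell_i,\ \dots,\ \nabla^{e_i-1}\ell_i\ \text{ form a basis of } M_i^\vee \text{ on } U.\tag{5.2}$$

By Facts 1 and 3, $\det\mathcal C_i$ has local generators $z_i$ with $\nabla z_i=0$. The Hasse invariant $\mathrm{Ha}$ is a section of $\lambda^{p-1}$, locally equal to $\prod\ell_i(z_i)$ up to a unit.

**Lemma 5.1.** *For large $\mathfrak p$, the section $\mathrm{Ha}$ is non-zero, and its order at every point of $C_{\mathfrak p}$ is at most $c$.*

*Proof.* We have $\partial^j(\ell_i(z_i))=(\nabla^j\ell_i)(z_i)$, and $z_i$ vanishes nowhere. By (5.2), the order of $\ell_i(z_i)$ at a point of $U$ is less than $e_i$.

At a point of $D$ with local parameter $t$, put $\vartheta=t\,d/dt$. The forms $\nabla_\vartheta^j\ell_i$ with $j<e_i$ are regular. Their determinant is non-zero in characteristic zero, so it has order at most $c$ for large $\mathfrak p$. Their values $\vartheta^j(\ell_i(z_i))$ at $z_i$ have order at least that of $\ell_i(z_i)$. By Cramer's rule, this last order is at most that of the determinant. ∎

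*Proof of Theorems 1.2 and 1.3.* In $Y\times U$, set
$$Z=\bigcup_i\{\ell_i=\nabla\ell_i=0\}\ \cup\ \bigcup_{i\ne j}\{\ell_i=\ell_j=0\}.$$
Over the geometric generic point of $U_E$, the divisor of $\ell_i$ on $Y_i$ is reduced and irreducible, because $L_i$ generates $\operatorname{Pic}Y_i$. The form $\nabla\ell_i$ is not proportional to $\ell_i$, so it does not vanish on this divisor. Hence Theorem 4.1 applies to $Z$.

If $x\in U(k)$ is a multiple zero of $\mathrm{Ha}$, then $(\sigma(x),x)\in Z$. By Theorem 4.1 and (5.1), there are $O(p^{1-1/(2d)})$ such points. By Lemma 5.1, these points and the points of $D$ have total multiplicity $O(p^{1-1/(2d)})$. The divisor of $\mathrm{Ha}$ has degree $(p-1)\deg\lambda$, and the theorems follow. ∎

## 6. Local monodromy at a simple zero

In Sections 6 and 7 we keep the setting of Section 5 with $r=1$, and we drop the index $i$.

**Proposition 6.1.** *For large $\mathfrak p$, let $x\in U(k)$ be a simple zero of $\mathrm{Ha}$. Then $\det\rho_{\mathfrak p}$ maps the inertia group at $x$ onto $\mathbb Z_p^\times$.*

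*Proof.* Let $W=W(k)$. Identify the completed local ring of $U_W$ at $x$ with $W[[t]]$, and let $\tau$ be the lift of Frobenius with $\tau(t)=t^p$. In this proof $\nabla$ means $\nabla_{d/dt}$.

Over $W[[t]]$, the module $H$ carries the $\tau$-linear crystalline Frobenius $\Phi$. It satisfies
$$\nabla\Phi=pt^{p-1}\Phi\nabla,\qquad \langle\Phi u,\Phi v\rangle=p^n\tau\langle u,v\rangle.$$
Modulo $p$, it kills $F^1$ and induces $\varphi$. It therefore acts on $M$, and $\Phi(\ker\ell)\subset pM$. The local system $\rho_{\mathfrak p}$ corresponds to the unit-root subcrystal of $H$ ([Ka2, Section 4], [Il1, II.5]). So its determinant corresponds to the unit-root line of $M$ over the $p$-adic completion of $W[[t]][1/t]$.

*Step 1: the unit root modulo $p^2$.* Choose $v_0\in M$ with $\ell(v_0)=1$, and write
$$\Phi v_0=av_0+b,\quad b\in\ker\ell,\qquad y=\Phi b/p\in M.$$
Modulo $p$, the vector $z=\Phi v_0$ generates $\det\mathcal C$ and is killed by $\nabla$. The function $a=\ell(z)$ has a simple zero.

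The unit-root line has a generator $v_0+w$ with $\ell(w)=0$. Write $\Phi(v_0+w)=\mu(v_0+w)$. Then $w\equiv b/a\pmod p$, and
$$\mu=a+\ell(\Phi w)\equiv a+p\,a^{-p}\ell(y)\pmod{p^2}.$$
Write $a=tu+pa_1$ with $u\in W[[t]]^\times$ and $a_1\in W[[t]]$. We obtain
$$\mu\equiv tu(1+p\alpha)\pmod {p^2},\qquad \alpha=\frac{\ell(y)}{a^{p+1}}+O(t^{-1})\in k((t)).\tag{6.1}$$

*Step 2: the pole of $\alpha$.* We now work modulo $p$. Apply $\ell$ to $\nabla(av_0+b)=0$ and evaluate at $t=0$. This gives $\ell(\nabla b)(0)=-a'(0)\ne0$. Moreover
$$\nabla y=t^{p-1}\Phi(\nabla b)=t^{p-1}\ell(\nabla b)^p z,$$
so $\nabla y$ has order exactly $p-1$.

Write $\ell(y)/a=\sum_{i\ge-1}\gamma_it^i$ and put $y_0=y-\gamma_0z$. Then $\nabla y_0=\nabla y$. If $y_0$ had order $j\ge1$, then $\nabla y_0$ would have order $j-1$ when $p\nmid j$, and at least $j$ when $p\mid j$. Neither order can equal $p-1$. Thus $y_0(0)\ne0$.

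Assume $p>e$, where $e$ is the rank of $M$. Since $\nabla y_0=O(t^{p-1})$, for $j<e$ the $j$-th derivative of $\ell(y_0)$ at $0$ equals $(\nabla^j\ell)(y_0)(0)$. By (5.2), one of these numbers is non-zero. Hence
$$\ell(y_0)=a\sum_{i\ne0}\gamma_it^i$$
has order less than $e$. So there is a least index $i\ne0$ with $\gamma_i\ne0$, and it satisfies $-1\le i\le e-2$.

We have $a^{-p}=\kappa t^{-p}(1+O(t^p))$ with $\kappa\in k^\times$. Therefore
$$\alpha=\kappa\gamma_0t^{-p}+\kappa\gamma_it^{i-p}+O(t^{i+1-p})+O(t^{-1}).$$
Modulo elements of the form $\xi^p-\xi$, the first term may be replaced by a multiple of $t^{-1}$. The resulting series has a pole of order $p-i$, which is at least $2$ and prime to $p$. Thus $\alpha$ is not of the form $\xi^p-\xi$ with $\xi\in k((t))$.

*Step 3: conclusion.* The character $\det\rho_{\mathfrak p}$ gives the Galois action on the invertible solutions of $\tau(v)\mu=v$. By (6.1), a solution modulo $p^2$ is
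$$v=t^{-1/(p-1)}\,u_1\,(1+p\xi).$$
Here $u_1\in W[[t]]^\times$ satisfies $\tau(u_1)u=u_1$, which is solvable because $k$ is algebraically closed, and $\xi^p-\xi=-\alpha$.

Inertia acts on the first factor by a character of order $p-1$. By Step 2, it acts on the last factor by a character of order $p$. So it surjects onto $(\mathbb Z/p^2)^\times$, and hence onto $\mathbb Z_p^\times$. ∎

## 7. From bounded height to big monodromy

Let
$$V=\{v\in Q\otimes K^{\rm sep}:\pi\varphi(\mathrm{Fr}^*v)=v\}.$$
Since $\mathrm{Ha}\ne0$, we have $V\otimes_{\mathbb F_p}K^{\rm sep}=Q\otimes K^{\rm sep}$. The Galois action on $V$ is $\rho_{\mathfrak p}$ modulo $p$. Let $\Gamma\subset\mathrm{GL}(V)$ be its image.

### 7.1. Invariant subspaces

**Proposition 7.1.** *Fix $a,b\ge0$, and put $\mathbf T(V)=V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. For large $\mathfrak p$, every $\Gamma$-stable subspace $V'\subset\mathbf T(V)$ is stable under $\mathfrak{gl}(V)$.*

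*Proof.* By Galois descent, $V'\otimes K^{\rm sep}=\mathcal N\otimes K^{\rm sep}$ for a subspace $\mathcal N\subset\mathbf T(Q_K)$. Let $\nu$ be its dimension. It suffices to show that $\mathcal N$ is stable under the Lie algebra $\operatorname{End}(Q_K)$.

*Step 1: $\mathcal N$ has bounded height.* We argue as in [ABD, Section 4]. Let $\Delta$ be the divisor of $\mathrm{Ha}$. The inverse of $\pi\varphi$ has poles bounded by $\Delta$, so it induces an injection
$$\mathbf T(Q)\to\mathrm{Fr}^*\mathbf T(Q)(a\Delta).$$
This maps $\mathcal N$ onto $\mathrm{Fr}^*\mathcal N$ at the generic point. Taking degrees,
$$\deg\mathcal N\le p\deg\mathcal N+a\nu(p-1)\deg\lambda,$$
so $\deg\mathcal N\ge-a\nu\deg\lambda$. By Riemann–Roch, $\mathcal N$ has a Plücker vector $w$ with coordinates in $\mathcal L(c)$.

*Step 2: $\mathcal N$ is horizontal for every isotropic splitting.* A point $y\in Y(K)$ with $\ell(y)\ne0$ is the image of a section $s_y:Q_K\to H_K$ of $\pi$. It defines a connection $\nabla^y=\pi\nabla s_y$ on $Q_K$, and hence on $\mathbf T(Q_K)$.

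For $v\in V$ we have $s_\sigma(v)=\varphi(\mathrm{Fr}^*v)$, which is killed by $\nabla$. Thus $\nabla^\sigma$ kills $V$ and preserves $\mathcal N$.

Fix a section $s_0$ of $\pi$ over $U$, independent of $\mathfrak p$. Then
$$\nabla^y=\pi\nabla s_0+\theta\circ(s_y-s_0).$$
By Cramer's rule, the entries of $\ell(y)(s_y-s_0)$ are fixed linear forms in the Plücker coordinates of $y$, with coefficients in $\mathcal O(U)$. By Step 1, the minors of $(w,\ell(y)\nabla^yw)$ are therefore elements of $R_1\otimes\mathcal L(c)$. They vanish at $\sigma$, so they are zero by Proposition 3.2.

Hence every $\nabla^y$ preserves $\mathcal N$. The stabilizer $\mathfrak s\subset\operatorname{End}(Q_K)$ of $\mathcal N$ thus contains all the maps
$$\nabla^y-\nabla^\sigma=\theta\circ(s_y-s_\sigma).$$

*Step 3: $\mathfrak s$ contains $\operatorname{Hom}(Q_K,\operatorname{im}\theta)$.* Suppose first that $n\ge2$. We have $F^1=F^n\oplus H'$, where $H'=F^1\cap\mathcal C^\perp$. Griffiths transversality gives $\theta(F^n)=0$, so $\theta(H')=\operatorname{im}\theta$. Given any $\beta_1:Q_K\to H'$, define $\beta_2:Q_K\to F^n$ by
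$$\langle\beta_2q,s_\sigma q'\rangle=-\tfrac12\langle\beta_1q,\beta_1q'\rangle.$$
Then $s_\sigma+\beta_1+\beta_2$ has isotropic image. So $\theta\beta_1\in\mathfrak s$, as required.

Suppose now that $n=1$. Then $F^1=Q^\vee$, the map $\theta$ is symmetric, and $s_y-s_\sigma$ runs through all symmetric maps. Choose a basis in which $\theta$ is diagonal, with entries $a_i$, and let $E_{ij}$ be the matrix units. The algebra $\mathfrak s$ contains $a_iE_{ii}$ and $a_iE_{ij}+a_jE_{ji}$. If $a_i\ne0$ and $j\ne i$, it also contains
$$[E_{ii},\,a_iE_{ij}+a_jE_{ji}]=a_iE_{ij}-a_jE_{ji}.$$
Thus it contains $E_{ij}$ for every $j$ whenever $a_i\neq 0$, which proves the claim.

*Step 4: conclusion.* Put $I=\{q\in Q_K:q\otimes Q_K^\vee\subset\mathfrak s\}$. Since $\nabla^\sigma$ preserves $\mathcal N$, it preserves $\mathfrak s$ and $I$. By Step 3, $I$ contains $\operatorname{im}\theta$. For $q\in I$ and $u\in F^1$ we get
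$$\pi\nabla(s_\sigma q+u)=\nabla^\sigma q+\theta u\in I.$$
So $\pi^{-1}(I)$ is horizontal, and it contains $F^1$. In characteristic zero, finitely many derivatives of $F^1$ span $H$ generically, by irreducibility. This remains true for large $\mathfrak p$. Hence $I=Q_K$ and $\mathfrak s=\operatorname{End}(Q_K)$. ∎

### 7.2. Proof of Theorem 1.1

By the Lefschetz theorem, there is a curve mapping to $S$, defined over a number field, along which the monodromy is still big. Pulling back can only decrease the image of $\rho_{\mathfrak p}$. We may thus place ourselves in the setting of Section 5.

The ordinary locus is non-empty by Lemma 5.1. Since $\deg\lambda>0$, Theorem 1.2 provides a simple zero in $U(k)$ for large $\mathfrak p$. By Proposition 6.1, $\det\rho_{\mathfrak p}$ is surjective. This settles the case $h=1$, so assume $h\ge2$.

By Proposition 7.1, every $\Gamma$-stable subspace of $\operatorname{End}(V)$ is a Lie ideal. For large $p$, it is therefore $0$, the scalars, $\mathfrak{sl}(V)$ or $\operatorname{End}(V)$.

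Suppose that $p$ does not divide $\#\Gamma$. By Jordan's theorem, $\Gamma$ has an abelian normal subgroup of index at most $J=J(h)$. The span of this subgroup is $\Gamma$-stable and commutative, so it consists of scalars. The orbit of a line of $V$ then has $j\le J$ elements, and their product is a $\Gamma$-stable line in $\operatorname{Sym}^jV\subset V^{\otimes j}$. This contradicts Proposition 7.1, since $\operatorname{Sym}^jV$ has no $\mathfrak{gl}(V)$-stable line when $1\le j<p$.

Thus $\Gamma$ contains elements $\gamma$ of order $p$. Their logarithms span a non-zero $\Gamma$-stable space of trace zero, which must be $\mathfrak{sl}(V)$. The algebraic group generated by the one-parameter subgroups $\exp(t\log\gamma)$ is therefore $\mathrm{SL}(V)$. By Nori's theorem [No, Theorem B], for $p$ large in terms of $h$, the group $\Gamma$ contains all the $\mathbb F_p$-points of order $p$ of this algebraic group. Hence $\Gamma\supset\mathrm{SL}_h(\mathbb F_p)$.

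The closed commutator subgroup of the image of $\rho_{\mathfrak p}$ now lies in $\mathrm{SL}_h(\mathbb Z_p)$ and surjects onto $\mathrm{SL}_h(\mathbb F_p)$. For $p\ge5$, it equals $\mathrm{SL}_h(\mathbb Z_p)$ [Se, IV.3.4, Lemma 3 and Exercise 1]. As the determinant is surjective, the image is $\mathrm{GL}_h(\mathbb Z_p)$. ∎

## 8. Applications: a few examples

### 8.1. Hyperelliptic curves

Let $u\in E[x]$ be separable of degree $2g+1$, and consider the family
$$y^2=u(x)(x-t).$$
Send one root of $u$ to infinity. Up to a quadratic twist, we obtain the family of [KS, Theorem 10.1.16], so the monodromy is big. The Cornalba–Harris formula gives $\deg\lambda=g/2$, in agreement with the mass computed in [CP]. Theorems 1.1 and 1.2 give the following result.

**Corollary 8.1.** *For large $\mathfrak p$, the unit-root monodromy group of this family is $\mathrm{GL}_g(\mathbb Z_p)$. The number of $t\in k$ for which the curve is not ordinary is*
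$$\tfrac12gp+O\big(p^{1-1/(g^2+g)}\big).$$

Fix such a prime $\mathfrak p$, and let $q\to\infty$ through powers of its norm. By Chebotarev's theorem, the $p$-part of the class group at a random $t\in\mathbb F_q$ converges in law to $\operatorname{coker}(\gamma-1)$, with $\gamma$ Haar distributed in $\mathrm{GL}_g(\mathbb Z_p)$.

### 8.2. Pairs of supersingular invariants

*Proof of Corollary 1.5.* An open subset of the curve $P=0$ carries two non-isotrivial elliptic schemes with invariants $x$ and $y$. Their joint monodromy is Zariski dense in each factor of $\mathrm{SL}_2\times\mathrm{SL}_2$. If it were not dense in the product, Goursat's lemma would make the two local systems isomorphic on a finite cover. The elliptic schemes would then be isogenous there [De, 4.4.13], and $P$ would be modular.

Theorem 1.3 thus applies to the product, with the algebra $\mathbb Q\times\mathbb Q$ and $d=2$. A point where both fibres are supersingular is a multiple zero of the Hasse invariant, so there are $O(p^{3/4})$ of them. ∎

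### 8.3. Teichmüller curves

Consider a Weierstrass–Teichmüller curve $W_D$ in a Hilbert modular surface. Each of its two rank-two local systems has Zariski dense monodromy in $\mathrm{SL}_2$. Their Hodge bundles have different degrees, so they are not isomorphic on any finite cover. By Goursat's lemma, Theorem 1.3 applies with $d=2$. The two partial Hasse invariants therefore have $O(p^{3/4})$ common zeros.

For $W_{13}$ and $p$ inert in $\mathbb Q(\sqrt{13})$, Bogo and Li [BL] show that these invariants have $p/4+O(1)$ and $3p/4+O(1)$ zeros. They deduce that the number of supersingular points lies between $3p/4+O(1)$ and $p+O(1)$. We conclude that this number is
$$p+O(p^{3/4}).$$
For split $p$, the supersingular points are the common zeros, and their number is $O(p^{3/4})$.
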